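# An irrational trace in a full group C\*-algebra, and the failure of the Baum–Guentner–Willett conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated group whose *full* C\*-algebra contains a projection of irrational canonical trace. For this group the Baum–Connes assembly map with trivial coefficients is not surjective for any crossed-product functor. In particular, the Baum–Guentner–Willett reformulation of the Baum–Connes conjecture is false.

## 1. Introduction

Every crossed-product functor $\rtimes_\mu$ between the maximal and the reduced one has an assembly map $K_*^{\rm top}(\Gamma;A)\to K_*(A\rtimes_\mu\Gamma)$.

**Previous results.** Higson, Lafforgue and Skandalis [HLS] disproved the reduced Baum–Connes conjecture with coefficients. Baum, Guentner and Willett [BGW] then conjectured that assembly is an isomorphism for the smallest exact Morita compatible functor $\rtimes_{\mathcal E}$. They showed that some expander counterexamples become confirming examples. They also showed that Kazhdan projections, which obstruct the maximal assembly map, do not obstruct theirs. The published proof that $C^*_{\mathcal E}(\Gamma)=C^*_r(\Gamma)$ has a gap; see the erratum to [BEW], and [ABES].

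In 2026 OpenAI [OA] disproved the reduced conjecture without coefficients, in one case by a projection of irrational trace in $C^*_r(\Gamma)$. Yu [Yu] realised every trace in $(0,1)$. The spectral gaps behind these irrational-trace projections are proved in the regular representation, so the constructions do not provide projections in $C^*_{\mathcal E}(\Gamma)$. To my knowledge no counterexample to the conjecture of [BGW] was known, even with coefficients.

**New results.** Write $\tau$ for the canonical trace.

**Theorem 1.** *There are a finitely generated group $\Gamma$ and a projection $e\in C^*_{\max}(\Gamma)$ with $\tau(e)\notin\mathbb Q$.*

**Corollary 2.** *For every completion $C^*_\mu(\Gamma)$ between the full and the reduced one, the map $K_0^{\rm top}(\Gamma)\to K_0(C^*_\mu(\Gamma))$ is not surjective, even rationally. In particular, the Baum–Guentner–Willett conjecture fails with trivial coefficients.*

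*Proof.* The trace factors through $C^*_\mu(\Gamma)\to C^*_r(\Gamma)$, and so does the reduced assembly map. By [Lü, Theorem 0.3], the trace is rational on the image of the reduced assembly map. ∎

The group has torsion, and I do not claim that it is finitely presented. Nothing here concerns injectivity of assembly.

**Method.** Like us, Kaliszewski, Landstad and Quigg [KLQ] build the maximal object first, and regard exotic crossed products as its functorial quotients. They use this to carry good properties down to greatest lower bounds of functors. We carry down an obstruction. Corollary 2 applies to the crossed product of every coaction functor, including their smallest one with the correspondence property.

Constructing $e$ requires other tools. As in [OA, Yu], the trace is a sum over infinitely many finite pieces, and a code excludes nearly complete pieces. Our pieces are two-dimensional expanders, whose gap follows from the local angle criterion of [DJ, EJ] and therefore holds in every representation. We place them in a limit $G$ of virtually special hyperbolic groups by Dehn fillings (§§2, 4). Passing to matrices over $\mathbb F_q[G]$ makes the angles large (§§3, 5). Taking three commuting copies makes the trace computable (§6).

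## 2. Making fundamental groups of labelled graphs finite

Let $F$ be the free group on a finite set $S$. A directed graph with edges labelled by $S$ is *folded* if distinct edges with the same label share neither their initial nor their terminal vertex. Paths have labels in $F$, and the fundamental group of a rooted connected folded graph is a subgroup of $F$. We write $Y\times Y'$ for the fibre product over labels.

**Theorem 3.** *Let $Y_1,Y_2,\dots$ be finite connected folded graphs such that, for each $m$, the components of $Y_m\times Y_n$ have size bounded independently of $n$. Let $\mathcal R$ be a finite set of cyclically reduced words and $B\geq1$ an integer such that:*

- **(S1)** *each $r\in\mathcal R$ has length $>48B$, and no word of length $B$ occurs at two different places in the cyclic words $r^{\pm1}$, $r\in\mathcal R$;*
- **(S2)** *if the first $B$ letters of a cyclic conjugate $r'$ of some $r^{\pm1}$ can be read from a vertex of some $Y_n$, then $r'$ labels a closed path at that vertex.*

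*Then there are surjections of hyperbolic groups $\langle S\mid\mathcal R\rangle=G_0\to G_1\to\cdots$ such that:*

1. *$\pi_1Y_n$ has finite image in $G_m$ for $n\le m$;*
2. *for all $m,n$, every path in $Y_n$ whose label is trivial in $G_m$ is closed.*

*Once $G_m$ is constructed, $G_m\to G_{m+1}$ can be chosen injective on any given finite set.*

We use the following known results. "Special" means compact special; virtually special groups are residually finite.

- **(E1)** A finite $C'(1/6)$ presentation defines a hyperbolic, virtually special group [W1, Ag].
- **(E2)** Cone off uniformly quasiconvex subsets of a hyperbolic graph $C$. The result $\widehat C$ is hyperbolic, and geodesics of $C$ and $\widehat C$ with the same endpoints are uniformly Hausdorff close in $\widehat C$ [KR, §2].
- **(E3)** Let $H$ be an infinite, almost malnormal, quasiconvex subgroup of a virtually special hyperbolic group $G$. There is a finite-index subgroup $\dot H\le H$ with the following property. Prescribe a finite subset of $G$ and a depth. Let $K_H\le\dot H$ be normal of finite index in $H$ and avoid a suitable finite subset of $H\setminus\{1\}$. Let $K$ be its normal closure in $G$. Then:
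  - $G/K$ is hyperbolic and virtually special ([W2]; [AGM2, Corollary 2.8]).
  - $K\cap H=K_H$, and the prescribed set injects into $G/K$ [Osi].
  - For $x\in G$ and $1\ne k\in K$, a geodesic from $x$ to $kx$ in the cusped space of $(G,H)$ enters some horoball to the prescribed depth. Moreover, for some $k'\in K$ stabilising that horoball, $k'kx$ is strictly closer to $x$ than $kx$ is [GM, Theorem 6.7].

The proof adapts the height induction of [AGM1] to infinitely many subgroups at once.

### Leaves and sheets

For $g\in F$ and a vertex $y$ of some $Y_n$, the set
$$L=g\cdot\{\text{labels of paths starting at }y\}\subset F,$$
together with the group $H_L=g\pi_1(Y_n,y)g^{-1}$, is a *leaf*. A *sheet* is a nonempty intersection of finitely many leaves. Sheets span subtrees of the Cayley tree.

The group $\bigcap H_{L_i}$ acts on the sheet $\bigcap L_i$ with finitely many orbits, since the quotient is a component of a finite fibre product. The hypothesis on the $Y_n$ gives:

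**(F)** For a fixed leaf $L$ and $v\in L$, the pair $(L\cap L',\,H_L\cap H_{L'})$ takes finitely many values as $L'$ ranges over the leaves through $v$.

Hence boundedly many sheets contained in $L$ pass through each point, and the sheets in $L$ form finitely many $H_L$-orbits.

For a surjection $\phi:F\to G$, a *$\phi$-sheet* is the image of a sheet. Call $\phi$ *admissible* if $G$ is hyperbolic and virtually special and the following hold.

- **(A1)** If $v,w$ lie in a leaf $L$ and $\phi v=\phi w$, then $w\in H_Lv$.
- **(A2)** If sheets $A,A'$ meet, then $\phi A\cap\phi A'=\phi(A\cap A')$.
- **(A3)** There is $\beta$ such that, for all $\phi$-sheets $A,A'$ in the Cayley graph of $G$:
  - (a) $A$ is $\beta$-quasiconvex;
  - (b) if $A\cap A'\neq\emptyset$, every geodesic from $A$ to $A'$ comes within $\beta$ of $A\cap A'$;
  - (c) if $A\cap A'=\emptyset$, any two geodesics from $A$ to $A'$ come within $\beta$ of each other.

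The identity of $F$ is admissible. Condition (A1) is conclusion 2 of the theorem. By (A2), after translating by $\ker\phi$, a nonempty intersection of two $\phi$-sheets is a $\phi$-sheet.

### Passing to a quotient

Let $\phi:F\to G$ be admissible, with Cayley graph $C$. Let $\mathcal P$ be a $G$-invariant family of quasiconvex subsets of $G$ with finitely many orbits. For $P\in\mathcal P$, let $K_P\le G$ act on $P$ with finitely many orbits, with $K_{gP}=gK_Pg^{-1}$. Put $K=\langle K_P:P\in\mathcal P\rangle$. Form $\widehat C$ by joining a new vertex $c_P$ to every point of $P$, for each $P$.

**Lemma 4.** *Suppose $G/K$ is hyperbolic and virtually special. Suppose there are pseudometrics $d_P$ on $G$, an invariant integer-valued metric $\delta$ on $G$, and $\alpha>0$ such that:*

- **(R1)** *if $d_P(x,y)>\alpha$, every geodesic of $\widehat C$ from $x$ to $y$ passes through $c_P$;*
- **(R2)** *if $L$ is a leaf, $x,y\in\phi L$ and $d_P(x,y)>\alpha$, then $K_P\le\phi H_L$;*
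- **(R3)** *for $x\in G$ and $1\ne k\in K$, there are $P$ and $k'\in K_P$ with $d_P(x,kx)>4\alpha$ and $\delta(x,k'kx)<\delta(x,kx)$.*

*Then $F\to G/K$ is admissible.*

*Proof.* By (R2) and (A2), $K_P$ preserves every $\phi$-sheet of $d_P$-diameter $>\alpha$.

(A1). If $x,kx\in\phi L$ with $k\in K$, then (R3), (R2) and induction on $\delta(x,kx)$ give $k\in\phi H_L$. Now apply (A1) for $\phi$.

(A2). Let the $\phi$-sheets $A,A'$ meet at $v$. Represent a common point of their images by $x\in A$ and $kx\in A'$, with $\delta(x,kx)$ minimal. If $k\neq1$, take $P,k'$ from (R3). If $d_P(v,kx)>\alpha$, replace $kx$ by $k'kx\in A'$. Otherwise $d_P(x,v)>\alpha$, and we replace $x$ by $k'^{-1}x\in A$. Either move contradicts minimality, so $k=1$.

(A3). Consider a polygon with at most four corners in $G/K$. Each side is either a geodesic of $\widehat C/K$, or the image of a $\phi$-sheet containing the two corners. We claim that it lifts to a closed polygon of the same kind in $\widehat C$.

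Lift the sides successively, from $x$ to $kx$, with $\delta(x,kx)$ minimal. Lifts of geodesics are geodesics. If $k\ne1$, take $P,k'$ from (R3). Some side has corners at $d_P$-distance $>\alpha$. If it is a geodesic, it passes through $c_P$; apply $k'$ to everything after $c_P$. If it is a $\phi$-sheet, it is $k'$-invariant; apply $k'$ to its last corner and everything after. The new lift ends at $k'kx$, contradicting minimality. This proves the claim.

By (E2), properties (a)–(c) hold in $\widehat C$. Lifting a bigon, a triangle and a quadrilateral, respectively, proves them in $\widehat C/K$. The sets $P$ have images of bounded diameter in $G/K$, so the Cayley graph of $G/K$ is quasi-isometric to $\widehat C/K$. The Morse lemma now gives (A3). ∎

### Proof of Theorem 3

Below, $d_P(x,y)$ is the word distance between chosen nearest points of $P$ to $x$ and to $y$. A path in $\widehat C$ between group elements consists of *moves*, each an edge of $C$ or a passage through a cone point.

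*Step 1: $F\to G_0$ is admissible.* Let $\mathcal P$ consist of the axes of the conjugates of the relators, with $K_P$ generated by the corresponding conjugate. Let $\delta$ be the word metric and $\alpha=6B$. By (S1), (E1) applies, and distinct axes share fewer than $B$ edges.

Consider a geodesic of $\widehat C$ avoiding $c_P$. A move that changes the projection to $P$ changes it by at most $B$, and its endpoints are within distance $3$ of $c_P$. There are thus at most six such moves, which proves (R1). Condition (R2) follows from (S2). Finally, a nontrivial reduced word in $K$ contains more than half of a relator (Greendlinger's lemma), and one step of Dehn's algorithm gives (R3). Lemma 4 applies.

*Step 2: a minimal infinite sheet.* Let $\phi$ be admissible and $L$ a leaf with $\phi L$ infinite. For $v\in L$, (A2) shows that every $\phi$-sheet in $\phi L$ through $\phi v$ is the image of a sheet in $L$ through $v$. By (F), chains of $\phi$-sheets in $\phi L$ have bounded length, and the finite $\phi$-sheets in $\phi L$ have bounded diameter.

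Choose a minimal infinite $\phi$-sheet $P\subset\phi L$. Its stabiliser $H$ acts on it with finitely many orbits, so $H$ is quasiconvex.

We claim that the $\phi$-sheets $A\not\supset P$ have uniformly bounded $d_P$-diameter. If $A\cap P\ne\emptyset$, this intersection is finite by minimality, so it has bounded diameter. Apply (b) to a shortest path from $x\in A$ to $P$: its endpoint is within $2\beta$ of $A\cap P$. If $A\cap P=\emptyset$, apply (c) to two such shortest paths, and use that projection to a quasiconvex set is coarsely Lipschitz. This proves the claim.

A translate $gP\ne P$ does not contain $P$, again by minimality. Hence distinct translates have bounded projections to each other, and $H$ is almost malnormal.

*Step 3: filling.* Put $\mathcal P=G\cdot P$. Along a geodesic of $\widehat C$ avoiding $c_P$, each move changes the projection to $P$ by a bounded amount. A subsegment outside a sufficiently large ball about $c_P$ has bounded projection, because by (E2) the $C$-geodesic with the same ends stays far from $P$. The part between the first and last visits to that ball has bounded length. So (R1) holds for some $\alpha$, which we also take larger than the bound in Step 2.

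If a leaf image $\phi L'$ has $d_P$-diameter $>\alpha$, then $P\subset\phi L'$. Fix $v\in L$ with $\phi v\in P$, and translate $L'$ by $\ker\phi$ so that $v\in L'$. The group $J=\phi(H_L\cap H_{L'})$ has finitely many orbits on $\phi(L\cap L')\supset P$. Hence $J\cap H$ has finite index in $H$. By (F) only finitely many groups $J$ occur. So (R2) holds whenever $K_P$ lies in a certain finite-index subgroup of $H$.

By residual finiteness we can choose such a $K_P$ as in (E3). Let $\delta$ be the cusped metric. A cusped geodesic enters and leaves a horoball uniformly near the projections of its endpoints to the corresponding coset. A large prescribed depth therefore gives (R3).

By Lemma 4 the new quotient is admissible. It is injective on a prescribed finite set, and $P$ has finite image in it. The number of $H_L$-orbits of sheets in $L$ with infinite image has dropped. After finitely many repetitions $L$, and hence $H_L$, has finite image. Doing this for a leaf of $Y_{m+1}$ produces $G_{m+1}$ from $G_m$. ∎

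## 3. Almost commuting projections

Let $q$ be a prime. We use the following theorem of Ershov and Jaikin-Zapirain [EJ, §5]. There is an absolute constant $\kappa>0$ such that, for every unital ring $R$ and every unitary representation of $\mathrm{EL}_3(R)$ without nonzero invariant vectors, each unit vector is moved at least $\kappa$ by some elementary matrix.

**Lemma 5.** *Let the countable $\mathbb F_q$-algebra $R$ be generated by unital subalgebras $R_1,R_2$. In a unitary representation of $\mathrm{EL}_3(R)$, let $\Pi_1,\Pi_2,\Pi$ be the projections onto the fixed vectors of $\mathrm{EL}_3(R_1),\mathrm{EL}_3(R_2),\mathrm{EL}_3(R)$. Then*
$$\|\Pi_1\Pi_2-\Pi\|\le(10\kappa^{-1}+3)\,q^{-1/2}.$$

*Proof.* We use spectral measures, in the manner of [Sh]. Assume $\Pi=0$, and let $\xi,\eta$ be unit vectors in the ranges of $\Pi_1,\Pi_2$.

The characters of $V=e_{13}(R)e_{23}(R)$ are pairs $f=(f_1,f_2)$ of linear functionals on $R$. The spectral measure $\mu$ of a vector fixed by $\mathrm{EL}_3(R')$ is invariant under
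$$f_2\mapsto f_2+f_1(r\,\cdot)\qquad\text{and}\qquad f_1\mapsto f_1+f_2(r\,\cdot)\qquad(r\in R').$$
For an invariant Borel set $Z$ and a subspace $W\subset R$, it follows that
$$\mu\{f\in Z: f|_W=0,\ f|_{R'W}\neq0\}\le 2\mu(Z)/q. \tag{1}$$
Indeed, suppose $R''\subset R'$ is a finite-dimensional subspace and $f_1|_{R''W}\ne0$. Then at most a fraction $1/q$ of the $r\in R''$ make $f_2+f_1(r\,\cdot)$ vanish on $W$. Average over $r$, exhaust $R'$, and exchange the indices.

The set $\{f_1=0,\ f_2\ne0\}$ has $q$ disjoint translates under $e_{21}(\mathbb F_q)$. So the projections of $\xi$ onto the fixed vectors of $e_{13}(R)$ and of $V$ differ by at most $q^{-1/2}$. By symmetry, the same holds for any root subgroup and the row or column group containing it.

Every root subgroup is reached from $V$ in at most five such steps. Thus the $V$-fixed component $\xi_V$ of $\xi$ is moved at most $10q^{-1/2}$ by every elementary matrix. Hence $\|\xi_V\|\le10\kappa^{-1}q^{-1/2}$.

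Put $W_{-1}=0$ and $W_0=R_2$. For $n\geq1$, put $W_n=R_1W_{n-1}$ if $n$ is odd and $W_n=R_2W_{n-1}$ if $n$ is even. These spaces increase to $R$. The *level* of $f\ne0$ is the least $n$ with $f|_{W_n}\ne0$.

For odd $n$, the sets $Z_n=\{f|_{W_{n-2}}=0,\ f|_{W_n}\ne0\}$ are disjoint and invariant for $R'=R_1$. By (1) with $W=W_{n-1}$, the odd levels have $\mu_\xi$-measure at most $2/q$. Likewise the positive even levels have $\mu_\eta$-measure at most $2/q$, and level $0$ is $\mu_\eta$-null. Therefore $|\langle\xi,\eta\rangle|\le\|\xi_V\|+2\sqrt{2/q}$. ∎

For a countable group $N$, identify $h\in N$ with $hI_3$ and put
$$\Phi(N)=\mathrm{EL}_3(\mathbb F_q[N])\cdot N\le \mathrm{GL}_3(\mathbb F_q[N]).$$
This functor preserves inclusions, surjections, finiteness and finite generation. If $N\le G$, then $\Phi(N)\cap G=N$.

Let $G$ be a quotient of $F$. Let $X$ be a rooted connected folded graph with a character $\chi$ of $\pi_1X$, and let $N_X$ be the image of $\pi_1X$ in $G$. In a unitary representation of $\Phi(G)$, define $Q(X)$ to be the projection onto
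$$\{\xi:\ \xi\text{ is fixed by }\mathrm{EL}_3(\mathbb F_q[N_X]),\ \text{and } h\xi=\chi(h)\xi\text{ for all }h\in\pi_1X\}.$$
For any two such graphs,
$$\|Q(X)Q(X')-Q(X)\wedge Q(X')\|\le(10\kappa^{-1}+3)\,q^{-1/2}. \tag{2}$$
To see this, write $Q(X)=Z_1\Pi_1$ and $Q(X')=\Pi_2Z_2$, where the $Z_i$ project onto the two eigenspaces. By Lemma 5 the product is close to $Z_1\Pi Z_2$. Put $N=\langle N_X,N_{X'}\rangle$. By Whitehead's lemma, $[N,N]\le\mathrm{EL}_3(\mathbb F_q[N])$. So $N$ acts on the range of $\Pi$ through an abelian group, and $Z_1\Pi Z_2=Q(X)\wedge Q(X')$.

## 4. The graphs and the relators

Fix a prime $p>10^4$. For $n\ge1$, let $\Omega_n\le \mathrm{SL}_3(\mathbb F_p[\varpi]/\varpi^{n+1})$ be generated by
$$U_1=e_{12}(\mathbb F_p),\qquad U_2=e_{23}(\mathbb F_p),\qquad U_3=e_{31}(\varpi\mathbb F_p).$$
These form a tower of finite $p$-groups with $|\Omega_n|\to\infty$. All are quotients of $\Lambda=U_1*U_2*U_3$. A bar denotes the image in a quotient.

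For $i\ne j$, the group $U_{ij}=\langle U_i,U_j\rangle\le\Omega_n$ is the Heisenberg group of order $p^3$. Its irreducible representations show that the averaging projections $\epsilon_i,\epsilon_j$ of $U_i,U_j$ always satisfy
$$\|\epsilon_i\epsilon_j-\epsilon_i\wedge\epsilon_j\|\le p^{-1/2}<0.01. \tag{3}$$

Elements of $\Omega_n$ or $\Lambda$ are *chambers*, and cosets $yU_i$ are *$i$-panels*. Cosets $yU_{ij}\subset\Omega_n$ are *residues*. Two chambers are adjacent if they share a panel.

**Lemma 6.** *There are a finite set $\mathcal C=\Omega_1\times\mathcal C'$ and colourings $c_n:\Omega_n\to\mathcal C$, with first coordinate $y\mapsto\bar y$, such that:*

- *(a) two maps $U_{ij}\to\mathcal C$ of the form $u\mapsto c_n(yu)$ that agree on at least 70% of $U_{ij}$ are equal;*
- *(b) for each $m$, connected sets of chambers $y\in\Omega_n$ with $c_n(y)=c_m(g\bar y)$ have size bounded independently of $n>m$ and $g\in\Omega_m$.*

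*Proof.* Take $\mathcal C'=\mathbb K^{10}$, where $\mathbb K$ is a finite field of characteristic $p$ with $|\mathbb K|\ge12p$. For each residue $R$ of $\Omega_1$, choose a linear check map $(\mathbb K^{10})^R\to\mathbb K^{3p^3}$. There are $9|\Omega_1|$ equations in all. We require that:

- any $3p^3$ columns of each check matrix are independent;
- the square system obtained by keeping the first nine coordinates of each chamber is invertible.

Both are nonempty Zariski-open conditions. For the second, let the three kinds of residue check coordinates 1–3, 4–6 and 7–9 respectively. So both can be met when $\mathbb K$ is large.

Each residue of $\Omega_n$ maps bijectively to one of $\Omega_1$, and we impose the same checks on it. Colourings satisfying all checks have property (a), by the first requirement.

The square system for $\Omega_n$ is a map of modules over the $p$-group $\ker(\Omega_n\to\Omega_1)$. On coinvariants it is the system for $\Omega_1$. By Nakayama's lemma it is surjective. Hence *any* tenth coordinate $a_n:\Omega_n\to\mathbb K$ extends to a colouring satisfying all checks.

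We choose the $a_n$ inductively by the Lovász local lemma, as in [Osa]. Fix integers $l_m$ with $\sum_m|\Omega_m|\,l_m2^{-l_m}\le\frac12$, and take $a_n$ uniformly at random. A bad event says, for some $m<n$ and $g\in\Omega_m$, that $a_n(y)=a_m(g\bar y)$ along a given simple path of $l_m$ chambers. It has probability $|\mathbb K|^{-l_m}$; give it weight $(2/|\mathbb K|)^{l_m}$.

A chamber is involved in at most $|\Omega_m|\,l_m(3p)^{l_m}$ events for each $m$, so their total weight is at most $\frac12$. The product of $1-\text{weight}$ over the events meeting a path of $l_m$ chambers is thus at least $2^{-l_m}$. The local lemma gives an $a_n$ avoiding all bad events. Since degrees are bounded, (b) follows. ∎

### The graphs

The *type* $\sigma$ of a panel of $\Omega_n$ is its set of colours. The type and one value determine the colouring of the panel. Choose a large prime $\ell>3$, and distinct $\ell$-th roots of unity $\zeta_\sigma\ne1$, one for each type. Let $S$ consist of letters $t_{\sigma,c}$ (for $c\in\sigma$) and $s_{c,i}$ (for $c\in\mathcal C$, $1\le i\le3$).

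A connected collection of coloured panels defines a folded graph whose vertices are those panels and their chambers. For each $i$-panel, of type $\sigma$, and each of its chambers, of colour $c$, the graph has:

- an edge from the panel to the chamber, with label $t_{\sigma,c}$ and weight $1$;
- a loop at the chamber, with label $s_{c,i}$ and weight $\zeta_\sigma$.

Multiplying weights defines a character $\chi$ of the fundamental group. The label of a loop does not record $\sigma$, but its weight does.

Let $X_n$ be the graph of all panels of $\Omega_n$. A *residue graph* is the graph of the $i$- and $j$-panels in a residue $yU_{ij}$, rooted at $y$. We identify residue graphs having the same colouring $u\mapsto c_n(yu)$.

Let $Y_n\to X_n$ be the $\ell$-fold cover given by $\ker\chi$. For $n>m$, the chamber pairs in a component of $X_m\times X_n$ have the form $(g\bar y,y)$ with $g$ fixed. By Lemma 6(b), the $Y_n$ satisfy the hypothesis of Theorem 3.

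### Patterns

The chamber–panel incidence graph of $\Lambda$ is a tree. A *shape* $\Sigma$ is a finite connected set of panels of $\Lambda$ whose union $|\Sigma|$ contains $1$. A *pattern* of shape $\Sigma$ is a map $T:|\Sigma|\to\mathcal C$ whose restriction to each panel $\lambda U_i\in\Sigma$ has the form $\lambda u\mapsto c_n(yu)$ for some $n,y$. We also write $T$ for its graph, rooted at $1$.

Put $\theta=0.49$, and fix $\nu$ with $p^{3/2}(0.48)^{2\nu-1}<\theta^{2\nu}$. For $i\ne j$ let $\mathcal W_{ij}=(U_i\times U_j)^\nu$. A word $w=(u_1,\dots,u_{2\nu})\in\mathcal W_{ij}$ defines the shape
$$\Sigma_w=\{U_i,\ u_1U_j,\ u_1u_2U_i,\ \dots,\ u_1\cdots u_{2\nu-1}U_j\}.$$
A shape is *$(i,j)$-large* if it equals $\bigcup_{w\in\mathcal W'}\Sigma_w$ for some $\mathcal W'\subset\mathcal W_{ij}$ of density $>\theta^{2\nu}$.

**Lemma 7.** *The image of an $(i,j)$-large shape covers at least 70% of $U_{ij}$.*

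*Proof.* Let $A,A'\subset U_{ij}$ be the unions of the images of its $i$-panels and $j$-panels, with densities $a,a'$. On $\ell^2(U_{ij})$, the operators $1_A\epsilon_i$ and $1_{A'}\epsilon_j$ are projections. By (3) their product has norm at most $\sqrt{aa'}+0.01$.

Any two projections satisfy $\|(EE')^\nu\|=\|EE'\|^{2\nu-1}$. Counting words therefore gives
$$\theta^{2\nu}<\big((1_A\epsilon_i1_{A'}\epsilon_j)^\nu\mathbf 1\big)(1)\le p^{3/2}\big(\sqrt{aa'}+0.01\big)^{2\nu-1}.$$
Hence $\sqrt{aa'}>0.47$. By (3) again, the complement of $A\cup A'$ has density at most
$$(1-a)(1-a')+0.01\le(1-\sqrt{aa'})^2+0.01<0.3.\qquad∎$$

**Proposition 8.** *There is a tower $G_0\to G_1\to\cdots$ of hyperbolic quotients of $F$, with the freedom of choice stated in Theorem 3, such that:*

- *(a) $\pi_1X_n$ has finite image in $G_m$ for $n\le m$;*
- *(b) a path in any $X_n$ whose label is trivial in some $G_m$ is closed and has weight $1$;*
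- *(c) for each pattern $T$ of $(i,j)$-large shape, in every representation of $\Phi(G_0)$ and for every $q$, either $Q(T)=0$, or $Q(T)\le Q(\rho)$ for an $ij$-residue graph $\rho$ with the same root colour.*

*Proof.* We use relators of Rips type. Let $T$ have large shape, and let $b$ label a loop at its root. A depth-first tour gives a reduced closed path that traverses every edge of $T$ except that loop. Let $a$ be its label. It neither begins nor ends with $b^{\pm1}$.

Call $T$ *realised* if it has a label-preserving map to some $X_n$. In that case $T(\lambda)=c_n(y\bar\lambda)$ for some $y$. By Lemmas 6(a) and 7, the residue graph $\rho_T$ at $y$ depends only on $T$.

If $ab$ can be read in $X_n$ from $y$, then $T$ is realised at $y$. Indeed, the letters $s_{c,i}$ label only loops and $X_n$ is folded. So the endpoint of a prefix in $X_n$ depends only on its endpoint in $T$.

If $T$ is realised, choose generators of $\pi_1\rho_T$ consisting of $b$ and finitely many nontrivial reduced words $z$ that neither begin nor end with $b^{\pm1}$. Otherwise take the single word $z=a$. For each of the finitely many pairs $(T,z)$, say $J$ in all, form
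$$r=z\,b^{j_1}\,a\,b^{j_2}\,a\cdots a\,b^{j_M}.$$
Here $M$ exceeds the lengths of all the words $a$ and $z$, and the $JM$ exponents are distinct integers in $[M,(J\ell+2)M]$. Their classes modulo $\ell$ can be prescribed. Since $\chi(b)\ne1$, we can arrange that $\chi(r)=1$ in $\rho_T$ when $T$ is realised, and $\chi(r)\ne1$ in $T$ otherwise.

Put $B=4(J\ell+3)M$. Every cyclic subword of $r$ of length $B$ contains a copy of $ab$. It also contains a whole displayed run $b^j$ with both neighbouring letters, and this run locates the subword. As $|r|\ge M^2$, (S1) holds for large $M$.

If such a subword or its inverse is read in $X_n$, then $T$ is realised there. So the subword extends to a closed path of weight $1$ reading the relator, which lifts to a closed path in $Y_n$. This is (S2).

Theorem 3 now gives (a) and (b). If $T$ is not realised, its relator forces $Q(T)=0$. If it is realised, each $z$ equals in $G_0$ an element of $\pi_1T$ of the same weight, so $Q(T)\le Q(\rho_T)$. ∎

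## 5. A spectral gap in every representation

Let $G$ be a quotient of $G_0$, embedded diagonally in $\Phi(G)^3$. In a unitary representation $\mathcal H$ of $\Phi(G)^3$, the three factors give commuting projections $Q^{(1)}(X),Q^{(2)}(X),Q^{(3)}(X)$. Let $\mathbf Q(X)$ be their product.

On $\mathcal H\otimes\mathbb C^{\mathcal C}$, with matrix units $\varepsilon_{c,c'}$, put
$$\mathbf Q_X=\mathbf Q(X)\otimes\varepsilon_{c,c},\qquad Q_X^{(a)}=Q^{(a)}(X)\otimes\varepsilon_{c,c},$$
where $c$ is the root colour of $X$.

*Orthogonality.* If patterns $T,T'$ disagree at a common chamber, then $Q_T^{(a)}Q_{T'}^{(a)}=0$. This is clear if the root colours differ. Otherwise, follow the path from the root to the first panel with different types $\sigma\ne\sigma'$. The loop at the chamber where we enter it gives one element of $F$ with the two eigenvalues $\zeta_\sigma\neq\zeta_{\sigma'}$. The same argument applies to residue graphs.

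For $\lambda\in|\Sigma|$, let $g_{T,\lambda}$ be the label of the tree path in $T$ from $1$ to $\lambda$, and put $(\lambda^{-1}T)(\lambda')=T(\lambda\lambda')$. Then $\mathbf Q(T)g_{T,\lambda}=g_{T,\lambda}\mathbf Q(\lambda^{-1}T)$. Define
$$W_{\Sigma,\lambda}=\sum_{T\text{ of shape }\Sigma}\mathbf Q(T)\,g_{T,\lambda}\otimes\varepsilon_{T(1),T(\lambda)},\qquad D_\Sigma=W_{\Sigma,1}=\sum_T\mathbf Q_T.$$
By orthogonality, $W_{\Sigma,\lambda}$ is a partial isometry from $D_{\lambda^{-1}\Sigma}$ onto $D_\Sigma$. Patterns that agree on common chambers satisfy $Q(T)\wedge Q(T')=Q(T\cup T')$. So (2) gives
$$W_{\Sigma,\lambda}W_{\Sigma',\lambda'}=W_{\Sigma\cup\lambda\Sigma',\,\lambda\lambda'}+O(q^{-1/2}), \tag{4}$$
where the constant depends only on the shapes. The error is zero if one of $\lambda^{-1}\Sigma$ and $\Sigma'$ contains the other.

For $u\in U_i$ write $W_u=W_{\{U_i\},u}$, where $i$ is part of the data when $u=1$. These operators form a unitary representation of $U_i$ on the range of $D_{\{U_i\}}$. Thus
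$$E_i=\frac1p\sum_{u\in U_i}W_u$$
is a projection. Put $\Delta=\sum_{i=1}^3(1-E_i)$.

**Proposition 9.** *If $q$ is large enough, the spectrum of $\Delta$ lies in $\{0\}\cup[1/50,3]$ in every unitary representation of $\Phi(G_0)^3$.*

*Proof.* We show that, for $i\ne j$ and large $q$,
$$\|E_iE_j-E_i\wedge E_j\|\le\theta. \tag{5}$$

Let $D=\sum_\rho\mathbf Q_\rho$, summed over the $ij$-residue graphs. For $u$ in $U_i$ or $U_j$, the operator $W_u$ commutes with $D$ and permutes its summands by moving the root. A word that is trivial in $U_{ij}$ acts on each summand by a closed path of weight $1$, hence trivially. So the range of $D$ carries a representation of $U_{ij}$, and (5) holds there by (3).

It remains to bound $(1-D)E_iE_j$. Take any sequence of primes $q\to\infty$ and any representations. Work in the C\*-algebra of bounded sequences of operators modulo null sequences, where (4) is exact. There the projections $D_w=D_{\Sigma_w}$ commute, and $\prod_{w\in\mathcal W'}D_w=D_{\bigcup\Sigma_w}$.

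If $\mathcal W'$ has density $>\theta^{2\nu}$, this product is at most $D$, by Proposition 8(c). Decomposing into the joint eigenspaces of the $D_w$ gives
$$\mathbb E_wD_w\le\theta^{2\nu}+D,$$
for $w$ uniform in $\mathcal W_{ij}$, and also for $w$ uniform in $\mathcal W_{ji}$.

By (4), $(E_iE_j)^\nu$ is the average over $w\in\mathcal W_{ij}$ of partial isometries from $D_{w^*}$ onto $D_w$, where $w^*=(u_{2\nu}^{-1},\dots,u_1^{-1})$. Represent the algebra faithfully. For unit vectors $\xi,\eta$ in the range of $1-D$, Cauchy–Schwarz gives
$$|\langle(E_iE_j)^\nu\xi,\eta\rangle|\le\mathbb E_w\|D_{w^*}\xi\|\,\|D_w\eta\|\le\theta^{2\nu}.$$
Thus $\|(1-D)E_iE_j\|\le\theta^{2\nu/(2\nu-1)}<\theta$. Since the sequence was arbitrary, (5) holds in all representations once $q$ is large.

Put $A_i=1-E_i$. By (5) and the structure of a pair of projections, $A_i+A_j$ has spectrum in $\{0\}\cup[1-\theta,2]$. Therefore
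$$\Delta^2=\sum_{i<j}(A_i+A_j)^2-\Delta\ \ge\ (1-2\theta)\Delta=\Delta/50.\qquad∎$$

Fix such a $q$. Choose $m_0$ so that every panel type occurs in some $X_n$ with $n\le m_0$. If $G$ is a quotient of $G_{m_0}$, then $\Phi(N_T)$ is finite for every one-panel pattern $T$. Hence $\Delta$ is a fixed element of $M_{\mathcal C}(\mathbb C[\Phi(G)^3])$.

By Proposition 9, continuous functional calculus gives its kernel projection
$$e_G\in M_{\mathcal C}\big(C^*_{\max}(\Phi(G)^3)\big).$$
These projections are compatible with quotient maps. We write $\tau$ also for $\tau\otimes\mathrm{Tr}$.

## 6. The trace at a hyperbolic stage

A *configuration* $\omega$ is defined like a pattern, but on all panels of $\Lambda$. The group $\Lambda$ acts on configurations by translation. Let $O_n$ be the orbit of the configuration $\lambda\mapsto c_n(\bar\lambda)$. Since $|\Omega_n|\to\infty$, Lemma 6(b) shows that infinitely many of the $O_n$ are distinct.

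**Proposition 10.** *Let $G=G_m$ with $m\ge m_0$. There are numbers $\mu_m(O)\ge0$, indexed by the orbits of configurations, such that:*

- *(a) only finitely many are nonzero, and $\tau(e_G)=\sum_O\mu_m(O)$;*
- *(b) if $\mu_m(O)>0$ and $G_m\to G_{m+1}$ is injective on a certain finite subgroup, then $\mu_{m+1}(O)=\mu_m(O)$;*
- *(c) $\mu_m(O_n)>0$ for $n\le m$.*

*Proof.* Work in the regular representation of $\Phi(G)^3$.

*Step 1: $e_G\le D_\Sigma$ for every shape.* Let $\Delta\xi=0$, so that $W_u\xi=\xi$ for all $u$. Call $\Sigma$ *good* if $D_\Sigma\xi=\xi$. The three shapes $\{U_i\}$ are good. If $\Sigma$ is good and $u\in U_i\in\Sigma$, then $u\Sigma$ is good, because $W_uD_\Sigma=D_{u\Sigma}W_u$.

Unions of good shapes are also good. This is where the three copies are used, by an argument familiar from three-prover games. Let $T,T'$ have good shapes $\Sigma,\Sigma'$. By orthogonality, $Q_T^{(a)}\xi=\mathbf Q_T\xi$ for $a=1,2,3$, and likewise for $T'$. For $a\neq b$, the projections in
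$$\xi_{T,T'}=Q_T^{(a)}Q_{T'}^{(b)}\xi$$
commute, so either index can be changed to the third without changing the vector. Such changes connect all six ordered pairs $(a,b)$. Hence $\xi_{T,T'}$ lies in the ranges of all six projections.

So $\xi_{T,T'}$ vanishes if $T,T'$ disagree, and otherwise lies in the range of $\mathbf Q_{T\cup T'}$. Since $\xi=\sum_{T,T'}\xi_{T,T'}$, the shape $\Sigma\cup\Sigma'$ is good. These operations generate all shapes.

*Step 2: finitely many configurations survive.* If $\mathbf Q_T\ne0$, then $\Phi(N_T)^3$ has an eigenvector in the regular representation. So it is finite, and $\tau(\mathbf Q_T)=|\Phi(N_T)|^{-3}$. Finite subgroups of a hyperbolic group have bounded order, so these traces take finitely many values.

Exhaust the panels by shapes $\Sigma_1\subset\Sigma_2\subset\cdots$. The patterns of these shapes with $\mathbf Q_T\neq0$ form a forest under restriction. Incomparable patterns have orthogonal projections, so the forest has finitely many branches. Along each infinite branch the decreasing projections stabilise.

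Thus $\mathbf Q_\omega\ne0$ for only finitely many configurations, and $D_{\Sigma_k}=\sum_\omega\mathbf Q_\omega$ for large $k$. By Step 1, $e_G\le\sum_\omega\mathbf Q_\omega$.

*Step 3: (a) and (b).* For an orbit $O$, the projection $D_O=\sum_{\omega\in O}\mathbf Q_\omega$ commutes with all $W_u$. Put $\mu_m(O)=\tau(e_GD_O)$. Then (a) holds.

On the range of $D_O$, the $W_u$ generate a unitary representation of $\Lambda$ that permutes the summands transitively, and $e_GD_O$ projects onto its invariant vectors. Fix $\omega\in O$. An invariant vector is determined by its $\omega$-component. This component can be any vector in the range of $\mathbf Q(\omega)$ that is fixed by the elements $g_{\omega,\lambda}$ with $\lambda\omega=\omega$. So $\mu_m(O)$ is the von Neumann dimension of this joint eigenspace.

If it is positive, the subgroup $H\le G$ generated by $N_\omega$ and these elements is finite. The dimension is then computed in the group algebra of the finite group $\Phi(H)^3$. This gives (b).

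*Step 4: (c).* Root $X_n$ at $1$ and put $N=N_{X_n}$. By Proposition 8, $N$ is finite and $\chi$ descends to $N$. Apply $\chi$ to the group elements in a matrix and take the determinant over $\mathbb F_q[\mathbb Z/\ell]$. This kills $\mathrm{EL}_3$ and sends $h\in N$ to $\chi(h)^3$. As $\ell\ne3$, it follows that $\chi$ extends to a character of $\Phi(N)$ that is trivial on $\mathrm{EL}_3(\mathbb F_q[N])$.

Hence the range of $\mathbf Q(X_n)$ contains a vector $\xi_0\neq0$ supported on $\Phi(N)^3$. For each chamber $y$, let $g_y$ label a path from $1$ to $y$ using only the letters $t_{\sigma,c}$. Put
$$\xi_y=g_y^{-1}\xi_0\otimes\delta_{c_n(y)}.$$
These vectors lie in the range of $D_{O_n}$. Closed paths of weight $1$ fix $\xi_0$, so $W_u\xi_{yu}=\xi_y$.

The supports of the $\xi_y$ are disjoint. Indeed, an overlap gives $g_yg_{y'}^{-1}\in\Phi(N)\cap G=N$, and then Proposition 8(b) forces $y=y'$. So $\sum_y\xi_y$ is a nonzero vector in the range of $e_GD_{O_n}$. ∎

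## 7. Proof of Theorem 1

Enumerate $\mathbb Q$ as $(r_m)_{m\ge m_0}$, and write $\tau_m=\tau(e_{G_m})$. We now use the freedom in choosing the tower.

Given $G_m$, choose $0<\eta_m<2^{-m}$ with $r_m\notin(\tau_m,\tau_m+\eta_m]$. Approximate $e_{G_m}$ within $\eta_m/(2|\mathcal C|)$, in the full norm, by a matrix $a_m$ over $\mathbb C[\Phi(G_m)^3]$. Choose a finite set $B_m\subset G_m$ containing:

- the identity, and the image of $B_{m-1}$ if $m>m_0$;
- the supports of all entries of the $3\times3$ matrices occurring in $a_m$;
- the finitely many finite subgroups from Proposition 10(b).

Take $G_m\to G_{m+1}$ injective on $B_m$. Let $G_\infty=\varinjlim G_m$ and $\tau_\infty=\tau(e_{G_\infty})$.

The set $B_m$ injects into $G_\infty$, so the trace of $a_m$ is unchanged in the limit. Hence $|\tau_\infty-\tau_m|\le\eta_m$.

By Proposition 10, every positive term of $\tau_m$ persists unchanged at all later stages. Each stage has finitely many positive terms, while each of the infinitely many orbits $O_n$ eventually contributes. So $(\tau_m)$ is nondecreasing and not eventually constant. Therefore
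$$\tau_m<\tau_\infty\le\tau_m+\eta_m\qquad\text{for all }m\geq m_0.$$
Thus $\tau_\infty\ne r_m$ for every $m$, and $\tau_\infty$ is irrational.

Finally, let $d=|\mathcal C|$ and $\Gamma=\Phi(G_\infty)^3\times\mathrm{Sym}(d+1)$. This group is finitely generated. The standard representation identifies $M_d(\mathbb C)$ with a summand of $\mathbb C[\mathrm{Sym}(d+1)]$. Under this identification, $e_{G_\infty}$ becomes a projection $e\in C^*_{\max}(\Gamma)$ with
$$\tau(e)=\frac{d}{(d+1)!}\,\tau_\infty\notin\mathbb Q.\qquad∎$$
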